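\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[all,cmtip]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\csupp}{\mathrm{csupp}}
\newcommand{\LL}{\mathbb L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Zl}[1]{\langle #1\rangle}

\begin{document}
\title[Distinction in arbitrary corank]{Derivatives at a point and representations of $p$-adic $\mathrm{GL}_N$ distinguished by $\mathrm{GL}_n$}
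\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field. For all $n<N$, we classify the irreducible smooth representations of $\mathrm{GL}_N(F)$ that carry a non-zero $\mathrm{GL}_n(F)$-invariant linear form. The case $N=n+1$ is due to Prasad and Venketasubramanian. The answer is stated in terms of bipartite matchings on Zelevinsky multisegments. The proof realizes a big theta lift as a derivative, and controls that derivative by maximal multisegments at a point.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$ and let $G_m=\mathrm{GL}_m(F)$. Fix integers $n,k\geq 1$, put $N=n+k$, and embed $G_n$ in $G_N$ by $g\mapsto \mathrm{diag}(g,I_k)$. An irreducible smooth complex representation $\pi$ of $G_N$ is called {\it distinguished} if
\[ \Hom_{G_n}(\pi,\mathbb C)\neq 0 . \]
This article determines the distinguished representations for all $n$ and $k$. Every character of $G_n$ extends to $G_N$, so this also determines all one-dimensional quotients of $\pi|_{G_n}$.

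The classification is known in corank $k=1$. It was found by Prasad \cite{Pr93} for $N=3$ and by Venketasubramanian \cite{Ve13} in general; the unitary case was studied by Flicker \cite{Fl93}. Later work treats modular coefficients \cite{SV17} and a quaternionic analogue \cite{CH26}, still in corank one. To our knowledge there has been no classification for any $k\geq 2$.

Our method starts from an idea of Chan \cite{Ch21}. He studies the derivatives which split a generalized Steinberg representation off an irreducible representation. Their non-vanishing is a question about socles of Jacquet modules, and he turns it into a counting question by means of maximal multisegments at a point. We use the same idea for derivatives which split off a character. In our problem the socle alone is not enough, and we also have to reach certain composition factors lying beyond it.

\subsection{Segments and matchings} \label{ss matchings}

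Let $\nu=|\det|_F$. A {\it segment} is a set $\Delta=\{\nu^a\rho,\nu^{a+1}\rho,\ldots,\nu^b\rho\}$ with $\rho$ irreducible and cuspidal, and a {\it multisegment} is a finite multiset of non-empty segments. Each irreducible representation can be written as $\Zl{\fm}$ in the Zelevinsky classification and as $\St(\fn)$ in the Langlands classification. We call $\fm$ and $\fn$ its Zelevinsky and Langlands multisegments. We write $\Delta\prec\Delta'$ if $\Delta$ precedes $\Delta'$, that is, if the two segments are linked and $\Delta$ ends first.

A segment is {\it short} if it has at most $k$ elements, and {\it long} otherwise. We call $\fm$ and $\Zl{\fm}$ short if all segments of $\fm$ are short. Put
\[ w=\frac{n-k-1}{2},\qquad u=-w,\qquad \LL=w+\mathbb Z=u+\mathbb Z . \]
We identify $c\in\LL$ with the character $\nu^c$ of $G_1$. Thus a segment in $\LL$ is an interval $[a,b]$, and we put $[c]=[c,c]$.

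Let $c\in \LL$. A {\it $c$-matching} of $\fm$ is a collection of pairs $(\Delta,\Delta')$ of segments of $\fm$ with
\[ c-1\in\Delta,\qquad c\in\Delta',\qquad \Delta\prec\Delta', \]
in which no two pairs have the same first entry and no two pairs have the same second entry. Here repeated segments of $\fm$ count as different. Let $\mu_c(\fm)$ be the largest size of a $c$-matching.

\subsection{Motivations from branching laws}

In corank one, the irreducible quotients of $\pi|_{G_n}$ are described in \cite{Ch22}. Applying that description $k$ times produces invariant forms. It does not give a classification, since there is no reason for an invariant form to factor through irreducible representations of the intermediate groups. Moreover $G_N/G_n$ is not spherical for $k\geq 2$, so arguments resting on multiplicity one are unavailable.

We pass instead to the big theta lift $\Theta(\pi)$ of $\pi$ to $G_{2k}$, defined in Section \ref{s theta}. The following is an instance of the familiar transfer of periods under theta correspondence (see e.g. \cite{GG14}).

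\begin{proposition} (see Proposition \ref{prop transfer})
The representation $\pi$ is distinguished if and only if $\Theta(\pi)$ has a short composition factor.
\end{proposition}

M\'inguez \cite{Mi08} determined the irreducible quotient of $\Theta(\pi)$. However, a short factor may occur without being a quotient (Example \ref{ex small lift}), and deciding when this happens is the main difficulty.

\subsection{Main results} \label{ss main}

The classification has two parts. The first one is the easier.

\begin{theorem} (=Theorem \ref{thm short})
Let $\pi$ be a short irreducible representation of $G_N$. Then $\pi$ is distinguished if and only if either $n\leq k$, or the Langlands multisegment of $\pi$ contains each of $[u],[u+1],\ldots,[w]$.
\end{theorem}

\begin{theorem} (=Proposition \ref{prop necessity}+Proposition \ref{prop sufficiency}) \label{thm long}
Let $\pi=\Zl{\fm}$ be an irreducible representation of $G_N$ which is not short. Then $\pi$ is distinguished if and only if the following four conditions hold.
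\begin{enumerate}
\item[(S)] There is exactly one long segment in $\fm$. It is a segment $\Delta_0=[s,t]$ in $\LL$ with
\[ u-k\leq s\leq u,\qquad w\leq t\leq w+k . \]
\item[(R)] $\mu_u(\fm_-+\Delta_0)=\mu_u(\fm_-)$, where $\fm_-$ consists of the segments of $\fm$ in $\LL$ that end before $s+k$.
\item[(L)] $\mu_{w+1}(\fm_++\Delta_0)=\mu_{w+1}(\fm_+)$, where $\fm_+$ consists of the segments of $\fm$ in $\LL$ that start after $t-k$.
\item[(C)] If $n>k$ and exactly one segment $\Delta_1$ of $\fm-\Delta_0$ contains $[u,w]$, then at least one of {\rm (R)} and {\rm (L)} also holds for $\fm-\Delta_1$.
\end{enumerate}
\end{theorem}

Here and below, `before' and `after' mean strict inequalities. Condition (C) does not follow from the others (Example \ref{ex coupling}). For unitary representations the matching conditions are automatic. Write $1_b$ for the trivial representation of $G_b$.

\begin{corollary} (=Corollary \ref{cor unitary})
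An irreducible unitary representation $\pi$ of $G_N$ is distinguished if and only if either $n\leq k$ and $\pi$ is short, or $\pi\cong 1_b\times\sigma$ with $\sigma$ short, $b\geq n-k$ and $b\equiv N \pmod 2$.
\end{corollary}

The proof of Theorem \ref{thm long} has two ingredients. The first is a formula for $\Theta(\pi)$: one multiplies $\pi$ by a character of a very large general linear group, and then removes another such character from the opposite side (Proposition \ref{prop formula}). The second is a criterion for splitting a character off $\pi$ in such a way that a prescribed segment of $\fm$ is broken (Proposition \ref{prop key}). Applying the criterion at the two ends of $\Delta_0$ gives (R) and (L). Condition (C) ensures that both ends can be treated at once.

\subsection{Remarks}

Derivatives with respect to cuspidal representations go back to Jantzen \cite{Ja07} and M\'inguez \cite{Mi09}. Matching conditions for products with a segment representation are due to Lapid--M\'inguez \cite{LM16}, and algorithms for segment derivatives are given in \cite{CP25}. Lemma \ref{lem last segment} is close to those results, and we give a direct proof in the manner of \cite{Ch21}. The relation between the corank one classification and the theta lift from $G_2$ is noted in \cite{SV17}.

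The big theta lift to a group of equal or larger rank is known when one of two Godement--Jacquet $L$-factors is holomorphic at a certain point \cite{FSX18, CLLTZ25}. It is also known for characters \cite{CLLTZ25}. See \cite{Dr26} for ladder representations and \cite{Wu26} for questions of irreducibility. We need all irreducible representations and lifts in both directions, and we do not use these results.

\subsection{Organization of this article}

Section \ref{s prelim} collects standard facts. Section \ref{s point} studies derivatives at a point. Section \ref{s theta} relates distinction to $\Theta(\pi)$ and proves the formula for $\Theta(\pi)$. Short representations are treated in Section \ref{s short}, and the remaining ones in Section \ref{s long}. Section \ref{s examples} contains examples.

\subsection{Summary}

The steps are related as follows.
\[ \xymatrix@C=5pc{
\mbox{$G_n$-invariant forms on $\pi$} \ar@{<->}[r]^-{\text{Prop. \ref{prop transfer}}} & \mbox{short factors of $\Theta(\pi)$} \ar@{<->}[d]^{\text{Prop. \ref{prop formula}}} \\
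\mbox{matchings on $\fm$} \ar@{<->}[u]^{\text{Theorem \ref{thm long}}} \ar@{<->}[r]^-{\text{Prop. \ref{prop key}}} & \mbox{derivatives by characters} } \]

\section{Preliminaries} \label{s prelim}

\subsection{Notations}

Representations are smooth and complex. We write $\times$ for normalized parabolic induction. We write $r(\Pi)$ for a normalized Jacquet module of $\Pi$ along an upper triangular parabolic subgroup with two blocks. The block sizes will be clear from the context, and one of them may be zero. The cuspidal support, denoted $\csupp$, is a multiset. A {\it factor} means a composition factor.

We abbreviate $\Zl{[a,b]}$ to $\Zl{a,b}$. This is the character $\nu^{(a+b)/2}$ of $G_{b-a+1}$. We allow $b=a-1$, and empty segments are dropped from multisegments. For a non-empty segment $\Gamma$, let $\#_\Gamma(\fm)$ be the number of segments of $\fm$ containing $\Gamma$.

\subsection{Zelevinsky classification}

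We refer to \cite{Ze80} for the following. Label the segments $\Delta_1,\ldots,\Delta_l$ of $\fm$ so that $\Delta_i\not\prec\Delta_j$ for $i<j$, and put
\[ \zeta(\fm)=\Zl{\Delta_1}\times\cdots\times\Zl{\Delta_l},\qquad \widetilde\zeta(\fm)=\Zl{\Delta_l}\times\cdots\times\Zl{\Delta_1}. \]
For instance, one may arrange the segments of each cuspidal line by decreasing ends, or by decreasing starting points. Then $\Zl{\fm}$ is the socle of $\zeta(\fm)$ and the cosocle of $\widetilde\zeta(\fm)$, and it occurs with multiplicity one. If no segment of $\fm_1$ precedes a segment of $\fm_2$, then $\zeta(\fm_1+\fm_2)=\zeta(\fm_1)\times\zeta(\fm_2)$ and
\begin{align} \label{eqn split}
\Zl{\fm_2}\times\Zl{\fm_1}\twoheadrightarrow\Zl{\fm_1+\fm_2}\hookrightarrow\Zl{\fm_1}\times\Zl{\fm_2}.
\end{align}

Write $\fn\leq\fm$ if $\fn$ is obtained from $\fm$ by repeatedly replacing two linked segments by their union and intersection. The product of the $\Zl{\Delta_i}$, in any order, only has factors $\Zl{\fn}$ with $\fn\leq\fm$. Clearly
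\begin{align} \label{eqn monotone}
\fn\leq\fm\quad\Longrightarrow\quad \#_\Gamma(\fn)\geq\#_\Gamma(\fm)\ \mbox{ for all }\Gamma .
\end{align}
In particular, if $\fn\leq \fm$, then every segment of $\fm$ lies in a segment of $\fn$.

We need one fact relating the two classifications:
\begin{align} \label{eqn KZ}
\Zl{\fm}\cong\St(\fn)\quad\Longrightarrow\quad \#_{[c-1,c]}(\fn)=\mu_c(\fm)\ \mbox{ for all } c\in\LL .
\end{align}
Indeed, by \cite{MW86}, the left side is the rank of a matrix having independent generic entries at the pairs $(\Delta,\Delta')$ allowed in a $c$-matching, and zeros elsewhere. Formula (\ref{eqn KZ}) is the simplest case of the rank formula of Knight--Zelevinsky \cite{KZ96}.

\subsection{Geometric lemma} \label{ss geometric}

By \cite{BZ77}, $r(\Pi_1\times\Pi_2)$ has a filtration whose layers are induced from the various $r(\Pi_1)\boxtimes r(\Pi_2)$. For a product $\Zl{\Delta_1}\times\cdots\times\Zl{\Delta_l}$, the layers are
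\[ (\Zl{\Delta_1'}\times\cdots\times\Zl{\Delta_l'})\boxtimes(\Zl{\Delta_1''}\times\cdots\times\Zl{\Delta_l''}), \]
where each $\Delta_i$ is cut into an initial part $\Delta_i'$ and a final part $\Delta_i''$. We call these the {\it head} and the {\it tail} of $\Delta_i$. Either may be empty.

We use second adjointness in the form
\[ \Hom(\Pi_1\times\Pi_2,\Pi)\cong\Hom(\Pi_2\boxtimes\Pi_1,r(\Pi)). \]
It has the following consequence.

\begin{lemma} \label{lem quotient character}
Let $\tau_1,\ldots,\tau_l$ be irreducible, and suppose that $\Zl{\Delta}$ is a quotient of $\tau_1\times\cdots\times\tau_l$. Then $\tau_i=\Zl{\Gamma_i}$, where $\Gamma_l,\ldots,\Gamma_1$ are consecutive pieces of $\Delta$, listed from its start to its end.
\end{lemma}

\subsection{Two involutions}

Let $\iota(g)={}^tg^{-1}$. Then $(\Pi_1\times\Pi_2)^\iota\cong\Pi_2^\iota\times\Pi_1^\iota$, and $\pi^\iota\cong\pi^\vee$ for irreducible $\pi$ \cite{BZ76}. Hence $\Zl{\fm}^\iota\cong\Zl{\fm^\vee}$ and $\zeta(\fm)^\iota\cong\zeta(\fm^\vee)$, where $[a,b]^\vee=[-b,-a]$. We have $\mu_c(\fm)=\mu_{1-c}(\fm^\vee)$. Thus $\iota$ exchanges (R) and (L), and it preserves (S), (C) and distinction.

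The exact contravariant functor $\Pi\mapsto\Pi^*=(\Pi^\iota)^\vee$ on representations of finite length fixes the irreducible ones and reverses products. It exchanges $\zeta(\fm)$ and $\widetilde\zeta(\fm)$, and $\Ext^i(\Pi_1,\Pi_2)\cong\Ext^i(\Pi_2^*,\Pi_1^*)$.

\subsection{Maps to $\zeta(\fn)$}

The next lemma is the usual orthogonality of standard and costandard modules (compare \cite{Ka17}). We include a proof. We use the K\"unneth formula \cite{Ra07}, and the vanishing of all $\Ext$-groups between irreducible representations with different cuspidal supports.

\begin{lemma} \label{lem orthogonal}
If $\Ext^i(\widetilde\zeta(\fm),\zeta(\fn))\neq 0$ for some $i\geq 0$, then $\fm=\fn$.
\end{lemma}

\begin{proof}
The two multisegments have the same support, which we may assume to be non-empty. Choose $\rho$ in it such that $\nu\rho$ is not in it. Write $\fm=\fm_1+\fm_2$ and $\fn=\fn_1+\fn_2$, where $\fm_1$ and $\fn_1$ consist of the segments ending at $\rho$. Then $\zeta(\fn)=\zeta(\fn_1)\times\zeta(\fn_2)$.

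By Frobenius reciprocity, some layer of $r(\widetilde\zeta(\fm))$ has a non-zero $\Ext$-group with $\zeta(\fn_1)\boxtimes\zeta(\fn_2)$. Its heads have total support $\csupp(\fn_1)$, which contains every copy of $\rho$. So each segment of $\fm_1$ is its own head, and $\csupp(\fm_1)\subset\csupp(\fn_1)$. Applying $*$ gives the opposite inclusion. Since all these segments end at $\rho$, we get $\fm_1=\fn_1$. The layer is therefore $\widetilde\zeta(\fm_1)\boxtimes\widetilde\zeta(\fm_2)$. The K\"unneth formula and induction give $\fm_2=\fn_2$.
\end{proof}

\begin{corollary} \label{cor ext}
\begin{enumerate}
\item If $\Ext^i(\Zl{\fm},\zeta(\fn))\neq 0$ for some $i\geq 0$, then $\fn\leq\fm$.
\item Let $\Pi$ have finite length. If $\fn$ is maximal among the Zelevinsky multisegments of the factors of $\Pi$, then $\Hom(\Pi,\zeta(\fn))\neq 0$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), suppose $\fn\neq\fm$, and let $K$ be the kernel of $\widetilde\zeta(\fm)\to\Zl{\fm}$. By Lemma \ref{lem orthogonal}, $i>0$ and $\Ext^{i-1}(K,\zeta(\fn))\neq 0$. The factors of $K$ have multisegments smaller than $\fm$, and (1) follows by induction on $i$.

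For (2), take the last occurrence of $\Zl{\fn}$ in a composition series. This gives a submodule $\Pi'$ with quotient $\Zl{\fn}$ such that $\Zl{\fn}$ is not a factor of $\Pi/\Pi'$. By (1), $\Ext^1(\Pi/\Pi',\zeta(\fn))=0$. So the map $\Pi'\to\Zl{\fn}\to\zeta(\fn)$ extends to $\Pi$.
\end{proof}

\section{Derivatives at a point} \label{s point}

We say that a segment $\Delta$ {\it splits off} an irreducible representation $\pi$ if $\pi\hookrightarrow\Sigma\times\Zl{\Delta}$ for some $\Sigma$ of finite length. Using a composition series, one may take $\Sigma$ irreducible. This is the analogue, for $\Zl{\Delta}$ in place of $\St(\Delta)$, of the non-vanishing of the derivative $D_\Delta(\pi)$ of \cite{Ch21}. Fix $c\in\LL$ throughout this section.

\subsection{Maximal multisegment at a point}

\begin{definition}
Let $\Pi\neq 0$ have finite length. Consider the factors $\tau_1\boxtimes\tau_2$ of all the Jacquet modules $r(\Pi)$ such that $\csupp(\tau_2)$ lies in $c+\mathbb Z_{\geq 0}$. Let $\beta_c(\Pi)$ be the largest multiplicity of $c$ in such a $\csupp(\tau_2)$.
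\end{definition}

By the geometric lemma, $\beta_c$ is additive on products. It does not increase on passing to a subquotient. The multisegment $\fh$ below plays the role of the maximal multisegment at a point of \cite[Section 4]{Ch21}.

\begin{lemma} \label{lem beta}
Let $\pi=\Zl{\fm}$.
\begin{enumerate}
\item We have $\beta_c(\pi)=\#_{[c]}(\fm)-\mu_c(\fm)$.
\item There is an embedding $\pi\hookrightarrow\Sigma\times\Zl{\fh}$, where $\Sigma$ has finite length and $\fh$ consists of $\beta_c(\pi)$ segments starting at $c$. Each segment of $\fh$ splits off $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\pi=\St(\fn)$. The Jacquet modules of $\St([a,b])$ are $\St([i+1,b])\boxtimes\St([a,i])$. So $\beta_c(\St(\Delta))$ is $1$ if $\Delta$ starts at $c$, and $0$ otherwise. Hence $\beta_c(\pi)$ is at most the number of segments of $\fn$ starting at $c$. On the other hand, $\pi$ embeds in a product of the $\St(\Delta)$, $\Delta\in\fn$, in which the segments lying in $c+\mathbb Z_{\geq 0}$ come last. By Frobenius reciprocity the bound is attained. It equals $\#_{[c]}(\fn)-\#_{[c-1,c]}(\fn)$, and so (1) follows from (\ref{eqn KZ}).

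A Jacquet module of $\pi$ is the direct sum of its parts with fixed cuspidal support. So $\beta_c(\pi)$ is attained by an irreducible quotient $\tau_1\boxtimes\Zl{\fp+\fh}$, where the segments of $\fh$ start at $c$ and those of $\fp$ start after $c$. Frobenius reciprocity and (\ref{eqn split}) give $\pi\hookrightarrow\tau_1\times\Zl{\fp}\times\Zl{\fh}$. The segments of $\fh$ are pairwise unlinked, so $\Zl{\fh}$ is the product of their representations in any order. This proves (2).
\end{proof}

\subsection{A segment with the largest end}

\begin{lemma} \label{lem last segment}
Let $\Delta_0=[s,t]$ with $s\leq c\leq t$. Let $\fn$ be a multisegment all of whose segments in $\LL$ end before $t$. Then $[c,t]$ splits off $\Zl{\fn+\Delta_0}$ if and only if $\mu_c(\fn+\Delta_0)=\mu_c(\fn)$.
\end{lemma}

\begin{proof}
Let $\pi=\Zl{\fn+\Delta_0}$. It is a quotient of $\Zl{\fn}\times\Zl{\Delta_0}$, and so
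\begin{align} \label{eqn beta bound}
\beta_c(\pi)\leq\beta_c(\Zl{\fn})+1 .
\end{align}
By Lemma \ref{lem beta}(1), the matching condition says that (\ref{eqn beta bound}) is an equality.

Suppose it is an equality, and take $\fh$ as in Lemma \ref{lem beta}(2). Then $r(\Zl{\fn}\times\Zl{\Delta_0})$ has a factor $\tau\boxtimes\Zl{\fh}$. At most $\beta_c(\Zl{\fn})$ copies of $c$ in $\csupp(\fh)$ come from $\Zl{\fn}$, so $\Delta_0$ contributes a non-empty tail. Thus $t\in\csupp(\fh)$. Since $\csupp(\pi)$ contains no larger point of $\LL$, we get $[c,t]\in\fh$. Hence $[c,t]$ splits off $\pi$.

Conversely, let $\pi\hookrightarrow\sigma\times\Zl{c,t}$ with $\sigma$ irreducible. Some layer of $r(\Zl{\fn}\times\Zl{\Delta_0})$ maps onto $\sigma\boxtimes\Zl{c,t}$. In this layer the tail of $\Delta_0$ contains $t$, and by Lemma \ref{lem quotient character} it starts at $c$. So $\sigma$ is a quotient of $\Zl{\fn}\times\Zl{s,c-1}$. Applying $*$ to this surjection, we obtain
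\[ \pi\hookrightarrow\Zl{s,c-1}\times\Zl{\fn}\times\Zl{c,t}. \]
Now apply Lemma \ref{lem beta}(2) to $\Zl{\fn}$. Frobenius reciprocity then gives equality in (\ref{eqn beta bound}).
\end{proof}

\subsection{Breaking a prescribed segment}

We now allow the first factor to be a module $\zeta(\fn)$, and impose a condition on $\fn$.

\begin{proposition} \label{prop key}
Let $s\leq c\leq e\leq t$ be points of $\LL$. Suppose that $\Delta_0=[s,t]$ belongs to $\fm$ and that $\#_{[s,e]}(\fm)=1$. Write $\fm=\fm^{\geq e}+\Delta_0+\fm^{<e}$, where $\fm^{\geq e}$ consists of the segments of $\fm-\Delta_0$ in $\LL$ with end at least $e$. The following are equivalent.
\begin{enumerate}
\item[(a)] There is an embedding $\Zl{\fm}\hookrightarrow\zeta(\fn)\times\Zl{c,t'}$ for some $t'\geq c-1$ and some $\fn$ with $\#_{[s,e]}(\fn)=0$.
\item[(b)] $\mu_c(\fm^{<e}+\Delta_0)=\mu_c(\fm^{<e})$.
\end{enumerate}
Moreover, in every embedding as in {\rm (a)} we have $t'=t$, and the segments of $\fn$ in $\LL$ with end at least $e$ are exactly those of $\fm^{\geq e}$.
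\end{proposition}

\begin{proof}
Put $\pi'=\Zl{\Delta_0+\fm^{<e}}$ and $\pi''=\Zl{\fm^{\geq e}}$. The segments of $\fm^{\geq e}$ start after $s$, so none of them precedes a segment of $\Delta_0+\fm^{<e}$. By (\ref{eqn split}),
\[ \pi'\times\pi''\twoheadrightarrow\Zl{\fm}\hookrightarrow\pi''\times\pi' . \]

Assume (b). By Lemma \ref{lem last segment}, $\pi'\hookrightarrow\Zl{\fp}\times\Zl{c,t}$ for some $\fp$. The support of $\fp$ is $[s,c-1]+\csupp(\fm^{<e})$, so it contains no point $\geq e$ of $\LL$. Hence $\Zl{\fm}\hookrightarrow\zeta(\fm^{\geq e}+\fp)\times\Zl{c,t}$, which gives (a).

Assume (a). Then some layer of $r(\pi'\times\pi'')$ has a non-zero map to $\zeta(\fn)\boxtimes\Zl{c,t'}$. Refining this layer by composition series, we find factors $A_1\boxtimes A_2$ of $r(\pi')$ and $B_1\boxtimes B_2$ of $r(\pi'')$ with
\begin{align} \label{eqn two homs}
\Hom(A_1\times B_1,\zeta(\fn))\neq 0,\qquad \Hom(A_2\times B_2,\Zl{c,t'})\neq 0 .
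\end{align}
By Lemma \ref{lem quotient character}, $B_2=\Zl{c,i}$ and $A_2=\Zl{i+1,t'}$ for some $i$.

\smallskip
\noindent {\it Claim:} $t'=t$ and $i=c-1$.

\smallskip
\noindent {\it Proof of Claim:} The factor $A_1\boxtimes A_2$ comes from a layer of $r(\zeta(\Delta_0+\fm^{<e}))$. Let $[s,j]$ be the head of $\Delta_0$ in that layer. By (\ref{eqn two homs}), $\Zl{\fn}$ is a factor of $A_1\times B_1$. Since $\#_{[s,e]}(\fn)=0$, (\ref{eqn monotone}) forces $j<e$. Hence $\csupp(A_2)$ contains $[e,t]$, and it contains no point after $t$. So $t'=t$ and $i<e$. If $[c,i]$ were non-empty, it would contain the end of a segment of $\fm^{\geq e}$, contradicting $i<e$. This proves the claim.

\smallskip
Thus $\pi''$ contributes nothing to the second block of our layer, and the group of that block acts only through $r(\pi')$. So $r(\pi')$ has a non-zero quotient on which this group acts by the character $\Zl{c,t}$. In other words, $[c,t]$ splits off $\pi'$, and Lemma \ref{lem last segment} gives (b).

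Finally, $B_1=\pi''$ and $A_1=\Zl{\fp}$, where again $\csupp(\fp)$ contains no point $\geq e$ of $\LL$. So $A_1\times B_1$ is a quotient of $\widetilde\zeta(\fm^{\geq e}+\fp)$. By (\ref{eqn two homs}) and Lemma \ref{lem orthogonal}, $\fn=\fm^{\geq e}+\fp$.
\end{proof}

Applying $\iota$ gives the left version.

\begin{corollary} \label{cor key left}
Let $s\leq e\leq c\leq t$ be points of $\LL$. Suppose that $\Delta_0=[s,t]$ belongs to $\fm$ and that $\#_{[e,t]}(\fm)=1$. Let $\fm_{>e}$ consist of the segments of $\fm$ in $\LL$ starting after $e$. There is an embedding
\[ \Zl{\fm}\hookrightarrow\Zl{s',c}\times\zeta(\fn)\quad\mbox{with}\quad \#_{[e,t]}(\fn)=0 \]
if and only if $\mu_{c+1}(\fm_{>e}+\Delta_0)=\mu_{c+1}(\fm_{>e})$. In every such embedding $s'=s$, and $\fn$ and $\fm-\Delta_0$ have the same segments in $\LL$ with starting point at most $e$.
\end{corollary}

\section{The big theta lift as a derivative} \label{s theta}

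From now on $\pi$ is an irreducible representation of $G_N$. Let $M_{i,j}$ be the space of $i\times j$ matrices over $F$, and let $\mathcal S$ denote locally constant functions of compact support. The group $G_{2k}\times G_N$ acts on $\omega=\mathcal S(M_{2k,N})$ by
\[ (\omega(h,g)\phi)(X)=\nu(h)^{-N/2}\nu(g)^{k}\phi(h^{-1}Xg). \]
We define the representation $\Theta(\pi)$ of $G_{2k}$ as the space of coinvariants
\[ \Theta(\pi)=(\omega\otimes\pi)_{G_N}. \]
In the usual convention this is the big theta lift of $\pi^\vee$. The Fourier transform intertwines $\omega(h,g)$ with $\omega(\iota(h),\iota(g))$, and so
\begin{align} \label{eqn fourier}
\Theta(\pi^\iota)\cong\Theta(\pi)^\iota .
\end{align}

\subsection{A formula for $\Theta(\pi)$}

Fix $a\in\LL$ which is smaller than $u$ and than all points of $\csupp(\pi)$ in $\LL$, and such that $q:=w-a+1\geq N$. Put
\[ W=\pi\times\Zl{a,u-1}. \]
This is a representation of $G_{q+2k}$, because $N+u-a=q+2k$.

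\begin{proposition} \label{prop formula}
For every representation $\Sigma$ of $G_{2k}$, there is a natural isomorphism
\[ \Hom(\Theta(\pi),\Sigma)\cong\Hom(W,\Zl{a,w}\times\Sigma). \]
In particular, $\Theta(\pi)$ has finite length.
\end{proposition}

\begin{proof}
Let $\Omega\subset M_{q+2k,N}$ be the set of matrices of rank $N$. Let $G_{q+2k}\times G_N$ act on $\mathcal S(\Omega)$ by
\[ ((g',g)\phi)(X)=\nu(g')^{-(q+N)/2}\nu(g)^{q+k}\phi(g'^{-1}Xg). \]
The set $\Omega$ is the orbit of $X_0=\binom{I_N}{0}$, and $\Zl{a,u-1}$ is the character $\nu^{-q/2}$. Sending $\phi\otimes v$ to the function $g'\mapsto\int_{G_N}((g',g)\phi)(X_0)\,\pi(g)v\,dg$ gives the standard identification
\[ (\mathcal S(\Omega)\otimes\pi)_{G_N}\cong W . \]

Let $Q$ be the group of matrices $\begin{pmatrix} g_1&Y\\ &I_{2k}\end{pmatrix}$ with $g_1\in G_q$, and let $\eta$ be its character $\nu(g_1)^{(N-q)/2}$. Note that $(a+w)/2+k=(N-q)/2$. By Frobenius reciprocity,
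\[ \Hom(W,\Zl{a,w}\times\Sigma)\cong\Hom_{G_{2k}}\big((\mathcal S(\Omega)_{Q,\eta}\otimes\pi)_{G_N},\ \nu^{-q/2}\Sigma\big), \]
where the subscript $Q,\eta$ denotes twisted coinvariants. So it suffices to identify $\mathcal S(\Omega)_{Q,\eta}$ with $\omega$ twisted by $\nu(h)^{-q/2}$.

Write $X=\binom{X_1}{X_2}$ with $X_1\in M_{q,N}$ and $X_2\in M_{2k,N}$, and put
\[ J\phi(X_2)=\int_{M_{q,N}}\phi(X)\,dX_1 . \]
A change of variables shows that $J$ factors through $\mathcal S(\Omega)_{Q,\eta}$ and has the required equivariance under $G_{2k}\times G_N$.

The fibre of $\Omega$ over $X_2$ consists of the $X_1$ which are injective on $\ker X_2$. It is open in $M_{q,N}$, and it is non-empty since $q\geq N$. It is also a single $Q$-orbit. Indeed, given two points $X_1,X_1'$ of the fibre, choose $g_1$ with $g_1X_1=X_1'$ on $\ker X_2$; then $X_1'-g_1X_1=YX_2$ for some $Y$. By \cite[Proposition 2.36]{BZ76}, $\mathcal S(\Omega)_{Q,\eta}$ is the space of compactly supported sections of a sheaf on $M_{2k,N}$, whose stalks are the twisted coinvariants of the fibres. Each stalk therefore has dimension at most one, and $J$ is non-zero on each stalk. Hence $J$ induces an isomorphism $\mathcal S(\Omega)_{Q,\eta}\to\mathcal S(M_{2k,N})$.

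This also shows that $\Zl{a,w}\boxtimes\Theta(\pi)$ is a quotient of $r(W)$, which gives the last assertion.
\end{proof}

\subsection{Distinction and short factors}

\begin{proposition} \label{prop transfer}
The following are equivalent:
\begin{enumerate}
\item $\pi$ is distinguished;
\item $\Theta(\pi)$ has a short factor;
\item $\Hom(\Theta(\pi),\zeta(\fn))\neq 0$ for some short $\fn$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a non-trivial character $\psi$ of $F$. Let $U\subset G_{2k}$ consist of the matrices $\begin{pmatrix} I_k&Y\\ &I_k\end{pmatrix}$, with the character $\psi(\mathrm{tr}\,Y)$. Write $X=\binom{A}{B}$ with $A,B\in M_{k,N}$, and put
\[ \widehat\phi(C,B)=\int\phi(X)\,\psi(\mathrm{tr}\,AC)\,dA,\qquad C\in M_{N,k}. \]
In this model $U$ acts through multiplication by $\psi(\mathrm{tr}\,YBC)$, and $g\in G_N$ acts through the substitution $(C,B)\mapsto(g^{-1}C,Bg)$. Hence $\omega_{U,\psi}=\mathcal S(\{BC=I_k\})\cong\mathcal S(G_n\backslash G_N)$. As both groups are unimodular,
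\[ \Theta(\pi)_{U,\psi}\cong\pi_{G_n}. \]

The functor $\sigma\mapsto\sigma_{U,\psi}$ is exact. It is the generalized Whittaker functor for the nilpotent orbit with partition $(2^k)$. By \cite[Theorem E]{GGS17}, it is non-zero on an irreducible $\sigma$ if and only if this orbit lies in the wave front set of $\sigma$. By \cite[II.2]{MW87}, the wave front set of $\Zl{\fn}$ is the closure of one orbit, and the number of parts of its partition is the largest number of elements of a segment of $\fn$. A partition of $2k$ dominates $(2^k)$ exactly when it has at most $k$ parts. So $\sigma_{U,\psi}\neq 0$ if and only if $\sigma$ is short, and (1) is equivalent to (2).

Clearly (3) implies (2). Conversely, a multisegment which is maximal among those of the short factors is maximal among those of all factors, by (\ref{eqn monotone}). So (2) implies (3) by Corollary \ref{cor ext}(2).
\end{proof}

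\subsection{Two consequences of the geometric lemma}

\begin{lemma} \label{lem two embeddings}
Suppose $\Hom(\Theta(\pi),\zeta(\fn))\neq 0$. Then there are embeddings
\[ \pi\hookrightarrow\Zl{s',w}\times\zeta(\fn_L),\qquad \pi\hookrightarrow\zeta(\fn_R)\times\Zl{u,t'}, \]
where every segment of $\fn_L$ and of $\fn_R$ lies in a segment of $\fn$. If $n>k$, then $\csupp(\pi)=\csupp(\fn)+[u,w]$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop formula} there is a non-zero map $W\to\Zl{a,w}\times\zeta(\fn)$. This gives the last assertion. By second adjointness, $\Zl{a,u-1}\boxtimes\pi$ embeds in a layer of $r(\Zl{a,w}\times\zeta(\fn))$. So $\pi$ embeds in the product of the tails. Arrange $\zeta(\fn)$ by decreasing ends. A non-empty tail has the same end as its segment, so this product has the form $\Zl{s',w}\times\zeta(\fn_L)$. The second embedding follows by applying the first to $\pi^\iota$ and $\fn^\vee$, using (\ref{eqn fourier}).
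\end{proof}

\begin{lemma} \label{lem gluing}
For $t'\geq u-1$ in $\LL$ and $\Sigma$ of finite length,
\[ \Hom(W,\Sigma\times\Zl{a,t'})\cong\Hom(\pi,\Sigma\times\Zl{u,t'}). \]
\end{lemma}

\begin{proof}
The left side is $\Hom(r(W),\Sigma\boxtimes\Zl{a,t'})$. Since $a\notin\csupp(\pi)$, only one layer of $r(W)$ can have $a$ in the support of its second block, and so this layer is a direct summand. It is obtained from $r(\pi)$ by multiplying the second block on the right by $\Zl{a,u-1}$. Second adjointness in that block turns the left side into $\Hom(r(\pi),\Sigma\boxtimes\Zl{u,t'})$.
\end{proof}

\section{Short representations} \label{s short}

\begin{theorem} \label{thm short}
Let $\pi=\Zl{\fm}$ be short. Then $\pi$ is distinguished if and only if either $n\leq k$, or the Langlands multisegment of $\pi$ contains each of $[u],[u+1],\ldots,[w]$.
\end{theorem}

\begin{proof}
{\bf Case 1:} $n>k$, so that $N>2k$. By \cite[Th\'eor\`eme 1]{Mi08}, an irreducible representation $\sigma=\St(\fn)$ is a quotient of $\Theta(\pi)$ if and only if
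\[ \pi\cong\St(\fn+[u]+\cdots+[w]). \]
If $\pi$ is distinguished, then $\Theta(\pi)\neq 0$, and so $\pi$ has this form. Conversely, if $\pi$ has this form, then it is a factor of $\sigma\times 1_{n-k}$. Since $\pi$ is short, so is $\sigma$, by (\ref{eqn monotone}). Now Proposition \ref{prop transfer} applies.

\smallskip
\noindent {\bf Case 2:} $n\leq k$. The segment $[w+1,u-1]$ has $k-n$ elements, so $\fn=\fm+[w+1,u-1]$ is short. For $z\in\mathbb C$, let $\zeta_z(\fn)$ be the product defining $\zeta(\fn)$, with the terms coming from $\fm$ twisted by $\nu^z$. Consider
\[ \nu^z\pi\times\Zl{a,u-1}\hookrightarrow\nu^z\zeta(\fm)\times\Zl{a,w}\times\Zl{w+1,u-1}\longrightarrow\Zl{a,w}\times\zeta_z(\fn). \]
The second arrow is the standard intertwining operator which moves the untwisted terms into place. We realize all the spaces independently of $z$, by restricting functions to a maximal compact subgroup. The operator is then meromorphic in $z$ with poles of bounded order, and it is bijective for generic $z$ \cite[IV.1, IV.3]{Wa03}. The leading Laurent coefficient of the composite at $z=0$ is a non-zero map $W\to\Zl{a,w}\times\zeta(\fn)$. Propositions \ref{prop formula} and \ref{prop transfer} show that $\pi$ is distinguished.
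\end{proof}

\section{Representations with a long segment} \label{s long}

In this section $\pi=\Zl{\fm}$ is not short. Put $d=n-k=w-u+1$, so that $N=2k+d$.

\subsection{Counting segments around $\Delta_0$}

Assume (S). A segment of $\fm$ is a {\it left obstruction} if it precedes $\Delta_0$ and contains $u-1$. It is a {\it right obstruction} if it is preceded by $\Delta_0$ and contains $w+1$. A left obstruction contains $[s-1,u-1]$, and a right obstruction contains $[w+1,t+1]$. The numbers of elements of these two intervals add up to
\begin{align} \label{eqn obstruction size}
(u-s+1)+(t-w+1)=|\Delta_0|+2-d .
\end{align}

\begin{lemma} \label{lem counting}
Assume {\rm (S)}.
\begin{enumerate}
\item If there is no left (resp. right) obstruction, then {\rm (R)} (resp. {\rm (L)}) holds for every submultisegment of $\fm$ containing $\Delta_0$.
\item If there are obstructions of both kinds, then $n>k$, and at most one segment of $\fm-\Delta_0$ contains $[u,w]$.
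\item Suppose $n>k$ and $w\leq s+k$. Let $\fm'$ be obtained from $\fm$ by deleting the segments other than $\Delta_0$ that contain $[u,w]$. Then {\rm (R)} holds for $\fm'$ if and only if $\mu_u(\fm^{<w}+\Delta_0)=\mu_u(\fm^{<w})$, in the notation of Proposition \ref{prop key}.
\end{enumerate}
\end{lemma}

\begin{proof}
The segments of $\fm_-$ end before $t$. So in a $u$-matching of $\fm_-+\Delta_0$, the segment $\Delta_0$ can only be paired with a left obstruction. This and its mirror image give (1).

For (2), a left and a right obstruction are different segments. By (\ref{eqn obstruction size}),
\[ 2k+d\geq 2|\Delta_0|+2-d\geq 2k+4-d , \]
so $d\geq 2$. The two intervals counted in (\ref{eqn obstruction size}) are disjoint from $[u,w]$. If $j$ segments of $\fm-\Delta_0$ contain $[u,w]$, we may therefore add $jd$ to the right side. This forces $j\leq 1$.

For (3), the segments of $\fm^{<w}$ in $\LL$ all belong to $\fm'_-$. Any other segment of $\fm'_-$ has end at least $w$ and does not contain $[u,w]$. It thus starts after $u$, and cannot occur in a $u$-matching.
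\end{proof}

\subsection{Necessity}

\begin{proposition} \label{prop necessity}
If $\pi$ is distinguished, then {\rm (S)}, {\rm (R)}, {\rm (L)} and {\rm (C)} hold.
\end{proposition}

\begin{proof}
Choose a short $\fn$ as in Proposition \ref{prop transfer}(3), and take the embeddings of Lemma \ref{lem two embeddings}. Both $\fn_L$ and $\fn_R$ are short.

\smallskip
\noindent {\bf Step 1: Prove (S).}
Arrange the product $\widetilde\zeta(\fm)$ so that the starting points on each cuspidal line weakly increase. Since $\pi$ is a quotient of $\widetilde\zeta(\fm)$, some layer of $r(\widetilde\zeta(\fm))$ has a non-zero map to $\Zl{s',w}\boxtimes\zeta(\fn_L)$. By Lemma \ref{lem quotient character}, the starting points of its non-empty heads strictly decrease. Hence there is at most one non-empty head, and it is then $[s',w]$.

The product of the tails has $\Zl{\fn_L}$ as a factor, so all tails are short by (\ref{eqn monotone}). As $\fm$ is not short, it has exactly one long segment $\Delta_0=[s,t]$, with head $[s,w]$ and short tail $[w+1,t]$. Thus $w\leq t\leq w+k$. The same argument for $\pi^\iota$ gives $u-k\leq s\leq u$.

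\smallskip
\noindent {\bf Step 2: Prove (R) and (L).}
No short segment contains $[s,s+k]$. So Proposition \ref{prop key}, with $c=u$ and $e=s+k$, applies to the embedding $\pi\hookrightarrow\zeta(\fn_R)\times\Zl{u,t'}$. This gives (R), and (L) follows by symmetry.

\smallskip
\noindent {\bf Step 3: Prove (C).}
Let $\Delta_1$ be as in (C), and suppose that both (R) and (L) fail for $\fm-\Delta_1$. Then $\Delta_1$ belongs to $\fm_-$ and to $\fm_+$. In particular $w<s+k$, and $\Delta_1$ starts after $t-k\geq s$. Hence $\#_{[s,w]}(\fm)=1$.

Apply Proposition \ref{prop key} with $c=u$ and $e=w$. By Lemma \ref{lem counting}(3), its condition (b) fails. So some segment of $\fn_R$ contains $[s,w]$, and then so does some segment of $\fn$. By symmetry, some segment of $\fn$ contains $[u,t]$. These two segments are different, because $\fn$ is short.

By the last assertion of Lemma \ref{lem two embeddings}, each point of $[u,w]$ now occurs at least three times in $\csupp(\pi)$. By Lemma \ref{lem counting}(1), there are obstructions of both kinds. Counting also the points of $\Delta_0$ and of two obstructions outside $[u,w]$, we get from (\ref{eqn obstruction size}) that
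\[ 2k+d\geq 3d+(|\Delta_0|-d)+(|\Delta_0|+2-d)=2|\Delta_0|+2+d . \]
This contradicts $|\Delta_0|>k$.
\end{proof}

\subsection{Sufficiency}

We have to construct a non-zero map $W\to\Zl{a,w}\times\zeta(\fn)$ with $\fn$ short. Condition (R) lets us join $[a,u-1]$ to the part $[u,t]$ of $\Delta_0$. This produces a factor of $W$ whose multisegment contains $[a,t]$. Condition (L) then lets us remove $[a,w]$ from that factor. The factor need not be a quotient of $W$, so we must also show that the factors above it do not prevent the map from extending.

\begin{proposition} \label{prop sufficiency}
If {\rm (S)}, {\rm (R)}, {\rm (L)} and {\rm (C)} hold, then $\pi$ is distinguished.
\end{proposition}

\begin{proof}
{\bf Step 1: Choose a cutting point.}

\smallskip
\noindent {\it Claim:} After possibly replacing $\pi$ by $\pi^\iota$, there is $e\in\LL$ with $u\leq e\leq s+k$ such that
\begin{enumerate}
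\item[(i)] $\#_{[s,e]}(\fm)=1$;
\item[(ii)] $\mu_u(\fm^{<e}+\Delta_0)=\mu_u(\fm^{<e})$;
\item[(iii)] either $e\leq w$, or there is no right obstruction.
\end{enumerate}

\noindent {\it Proof of Claim:} For $e=s+k$, (i) and (ii) hold by (S) and (R). If one kind of obstruction is absent, we may assume that there is no right obstruction, and we take $e=s+k$. We make the same choice if $s+k\leq w$.

In the remaining case, Lemma \ref{lem counting}(2) shows that $n>k$ and that at most one segment $\Delta_1$ of $\fm-\Delta_0$ contains $[u,w]$. If $\Delta_1$ exists, we can arrange that $s\notin\Delta_1$ and that (R) holds for $\fm-\Delta_1$. Indeed, if $t\in\Delta_1$, then $\Delta_1\notin\fm_-$, and $s\notin\Delta_1$ because $\Delta_1$ is short. If $s\in\Delta_1$, we apply $\iota$ to return to this situation. If $\Delta_1$ contains neither $s$ nor $t$, we use (C), applying $\iota$ if necessary.

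Now take $e=\min(w,s+k)$. Only the case $e=w$ needs checking. A segment containing $[s,w]$ contains $[u,w]$, which gives (i). Lemma \ref{lem counting}(3) gives (ii). This proves the claim.

\smallskip
Put $\Gamma=[s,e]$. We call an irreducible representation $\Zl{\fp}$ {\it negligible} if $\#_\Gamma(\fp)\geq 2$.

\smallskip
\noindent {\bf Step 2: Find a factor $\Zl{\fp}$ of $W$.}
By (i), (ii) and Proposition \ref{prop key}, we have $\pi\hookrightarrow\zeta(\fn_0)\times\Zl{u,t}$ with $\#_\Gamma(\fn_0)=0$. Lemma \ref{lem gluing} gives a non-zero map
\[ W\longrightarrow\zeta(\fn_0)\times\Zl{a,t}=\zeta(\fn_0+[a,t]). \]
Let $I$ be its image. The socle $\Zl{\fn_0+[a,t]}$ of $I$ is not negligible. So there is a submodule $I'\subset I$ such that all factors of $I/I'$ are negligible and $I'$ has a non-negligible irreducible quotient $\Zl{\fp}$.

\smallskip
\noindent {\bf Step 3: Describe $\fp$.}
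We have $\fp\leq\fn_0+[a,t]$. The point $a$ is the smallest point of $\csupp(W)$ in $\LL$, and it occurs once. Hence $\fp=\fn_1+[a,t_1]$ with $t_1\geq t$. As $\Zl{\fp}$ is not negligible, $\#_\Gamma(\fn_1)=0$.

If $\Zl{\fp'}$ is negligible, then $\fp\not\leq\fp'$ by (\ref{eqn monotone}). So $\Ext^1(I/I',\zeta(\fp))=0$ by Corollary \ref{cor ext}(1), and the map $I'\to\Zl{\fp}\to\zeta(\fp)$ extends to $I$. We obtain a non-zero map from $W$ to $\zeta(\fp)=\zeta(\fn_1)\times\Zl{a,t_1}$. By Lemma \ref{lem gluing},
\[ \pi\hookrightarrow\zeta(\fn_1)\times\Zl{u,t_1}. \]
The last part of Proposition \ref{prop key} now shows that $t_1=t$ and that
\begin{align} \label{eqn same segments}
\mbox{$\fn_1$ and $\fm-\Delta_0$ have the same segments in $\LL$ with end at least $e$.}
\end{align}

Moreover, $\fn_1$ is short. Indeed, $\fm\leq\fn_1+[u,t]$, so a long segment of $\fn_1$ would lie in $\Delta_0$. By (\ref{eqn same segments}) it would even lie in $[s,e-1]$, which has at most $k$ elements.

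\smallskip
\noindent {\bf Step 4: Remove $[a,w]$ from $\Zl{\fp}$.}
We apply Corollary \ref{cor key left} to $\fp$ and its segment $[a,t]$, with $w$ and $t-k$ in the roles of $c$ and $e$. Since $\fn_1$ is short, $\#_{[t-k,t]}(\fp)=1$. Let $\fp_+$ consist of the segments of $\fn_1$ in $\LL$ starting after $t-k$. We have to check that
\begin{align} \label{eqn new matching}
\mu_{w+1}(\fp_++[a,t])=\mu_{w+1}(\fp_+).
\end{align}
In a $(w+1)$-matching, $[a,t]$ can only be a first entry. Its possible partners are the segments of $\fp_+$ which contain $w+1$ and end after $t$. By (\ref{eqn same segments}), these are exactly the right obstructions of $\fm$. They are also the possible partners of $\Delta_0$ in $\fm_++\Delta_0$, where $\Delta_0$ likewise can only be a first entry.

If there is no right obstruction, (\ref{eqn new matching}) follows. Otherwise $e\leq w$ by (iii). Then (\ref{eqn same segments}) shows that $\fp_+$ and $\fm_+$ have the same segments containing $w$ or $w+1$, and so (\ref{eqn new matching}) is condition (L).

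We obtain an embedding
\begin{align} \label{eqn final embedding}
\Zl{\fp}\hookrightarrow\Zl{a,w}\times\zeta(\fn),
\end{align}
where $\fn$ and $\fn_1$ have the same segments in $\LL$ with starting point at most $t-k$. Since $s\leq t-k$, this gives $\#_\Gamma(\fn)=0$. Also $\fn$ is short. Indeed, $\fp\leq\fn+[a,w]$, so a long segment of $\fn$ would lie in $[a,t]$. Not being a segment of $\fn_1$, it would start after $t-k$, which is impossible.

\smallskip
\noindent {\bf Step 5: Extend the map to $I$.}
We show that
\[ \Ext^1(\Zl{\fp'},\Zl{a,w}\times\zeta(\fn))=0 \]
for every negligible $\Zl{\fp'}$. Suppose not. By Frobenius reciprocity, the K\"unneth formula and Corollary \ref{cor ext}(1), $r(\Zl{\fp'})$ has a factor $\tau\boxtimes\Zl{\fn'}$ with $\csupp(\tau)=[a,w]$ and $\fn\leq\fn'$. This factor comes from a layer of $r(\zeta(\fp'))$ in which at most one head contains $s$. Two segments of $\fp'$ contain $\Gamma$, so the tail of one of them still contains $\Gamma$. By (\ref{eqn monotone}), $\#_\Gamma(\fn)\geq\#_\Gamma(\fn')\geq 1$, contradicting Step 4.

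Hence the composite of $I'\to\Zl{\fp}$ with (\ref{eqn final embedding}) extends to $I$. This gives a non-zero map $W\to\Zl{a,w}\times\zeta(\fn)$ with $\fn$ short. By Propositions \ref{prop formula} and \ref{prop transfer}, $\pi$ is distinguished.
\end{proof}

\section{Examples of distinguished representations} \label{s examples}

\subsection{Generic representations}

A generic representation is short, and the segments of its Langlands multisegment are pairwise unlinked. By Theorem \ref{thm short}, it is always distinguished if $n\leq k$, and never if $n\geq k+2$. If $n=k+1$, it is distinguished exactly when its Langlands multisegment contains $[0]$.

\subsection{Corank one}

Let $k=1$ and $N\geq 4$. No generic representation is distinguished, and (C) is vacuous. Theorem \ref{thm long} gives the following multisegments:
\begin{enumerate}
\item $[u-1,w+1]$, which is the trivial representation;
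\item $[u,w+1]+\{\chi\}$ for a character $\chi\neq\nu^{u-1}$ of $G_1$, and the duals of these;
\item $[u,w]+\fn$, where $\Zl{\fn}$ is a generic representation of $G_2$, and in $\fn$ the segment $[u-1]$ occurs at most as often as $[u]$, and $[w+1]$ at most as often as $[w]$.
\end{enumerate}
This recovers the classification of \cite{Ve13}.

\subsection{Unitary representations}

\begin{corollary} \label{cor unitary}
An irreducible unitary representation $\pi$ of $G_N$ is distinguished if and only if either $n\leq k$ and $\pi$ is short, or $\pi\cong 1_b\times\sigma$ with $\sigma$ short, $b\geq n-k$ and $b\equiv N\pmod 2$.
\end{corollary}

\begin{proof}
By \cite{Ta86}, $\pi=\Zl{\fm}$ is a product of Speh representations and complementary series, and the latter have no support in $\LL$. So the segments of $\fm$ in $\LL$ fall into families $\Delta,\nu\Delta,\ldots,\nu^j\Delta$, each symmetric about $0$. The Langlands segments of the corresponding Speh representation have $j+1$ elements. The families with $j=0$ correspond to the terms $1_b$ with $b\equiv N\pmod 2$. For $n>k$, the Langlands multisegment of such a term contains $[w]$ if and only if $b\geq n-k$, and it then contains all of $[u],\ldots,[w]$. So the case of short $\pi$ follows from Theorem \ref{thm short}.

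If $\pi$ is not short, (S) says precisely that $\pi\cong 1_b\times\sigma$ as in the statement, with $\Delta_0=[-t,t]$ and $b=2t+1$. We show that the other conditions then hold.

Let $\Delta$ be a left obstruction. It is short and starts before $-t$, so its centre is negative. Hence $\nu\Delta$ belongs to the same family. Both $\Delta$ and $\nu\Delta$ have starting point at most $s$, so they belong to $\fm_-$. A segment which contains $u-1$ and precedes $\nu\Delta$ or $\Delta_0$ is again a left obstruction. Given a $u$-matching of $\fm_-+\Delta_0$, delete the pairs whose first entry is a left obstruction, and insert $(\Delta,\nu\Delta)$ for every left obstruction $\Delta$. The result is a $u$-matching of $\fm_-$ of at least the same size. This proves (R), and (L) follows by symmetry.

For (C), if $\Delta_1\notin\fm_+$, then deleting it does not affect (L). If $\Delta_1\in\fm_+$, then it starts after $s$, and the argument above proves (R) for $\fm-\Delta_1$.
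\end{proof}

\subsection{Comparing with the small theta lift}

\begin{example} \label{ex small lift}
Let $(n,k)=(3,2)$, so that $u=w=0$, and let $\fm=\{[0,2],[0,1]\}$. Condition (S) holds and there is no obstruction, so $\pi=\Zl{\fm}$ is distinguished. The irreducible quotient of $\Theta(\pi)$ is $\Zl{[0,2]+[1]}$, which is not short.
\end{example}

\begin{example}
Let $(n,k)=(6,3)$, so that $w=1$, and let $\fm=\{[-2,1],[-1,1],[-3,-2]\}$. Condition (S) holds. The Langlands multisegment of $\pi=\Zl{\fm}$ is
\[ \{[1],[1],[0],[0],[-1],[-2,-1],[-3,-2]\}, \]
so $\Theta(\pi)\neq 0$. However, $\fm_-=\{[-3,-2]\}$ and (R) fails. Hence $\pi$ is not distinguished.
\end{example}

\begin{example} \label{ex coupling}
Let $(n,k)=(9,5)$, so that $w=\frac32$, and let
\[ \fm=\left\{[-\tfrac52,\tfrac52],\ [-\tfrac32,\tfrac32],\ [-\tfrac72,-\tfrac52],\ [\tfrac52,\tfrac72]\right\}. \]
The last two segments are obstructions, and each can be matched with $\Delta_1=[-\frac32,\frac32]$. So (S), (R) and (L) hold. Both (R) and (L) fail for $\fm-\Delta_1$, and therefore $\Zl{\fm}$ is not distinguished.
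\end{example}

\end{document}
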